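\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\nr}{\mathrm{nr}}

\begin{document}

\title{Global existence without decay for Klein-Gordon equations with different speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study semilinear systems of Klein-Gordon equations in dimension 3, with different speeds and an arbitrary quadratic nonlinearity $Q(u)$. We prove that small data in $H^s\times H^{s-1}$, for $s$ large, give global solutions which scatter. No spatial weight, angular regularity or symmetry is assumed. The result holds for all speeds if the masses are equal, and under an explicit nondegeneracy condition otherwise. Space-time resonances are allowed, and they need not be separated.
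\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}

We consider real functions $u=(u^k)_{1\le k\le k_0}$ on $\R\times\R^3$ solving
\begin{equation}\label{KG}
(\partial_t^2-c_k^2\Delta+m_k^2)u^k=Q^k(u),\qquad (u,\partial_tu)(0)=(u_0,\dot u_0).
\end{equation}
The speeds $c_k$ and the masses $m_k$ are positive, and $Q$ is smooth with $Q(u)=O(|u|^2)$. The basic example is the system of Germain~\cite{G}, which has two components, masses $1$, and speeds $1$ and $c$. Our question is whether smallness in a Sobolev space, with no localization, is enough for global existence and scattering.

\subsection{Known results}

\subsubsection{Localized data}
For a single equation, global existence goes back to Klainerman~\cite{K} and Shatah~\cite{S}. Germain~\cite{G} treated two speeds, for data in $H^N$ with a weight $|x|$ in $L^2$, under a condition of separation of resonances. Ionescu and Pausader~\cite{IP} removed that condition for equal masses, and allowed quasilinear terms. Deng~\cite{D} then covered all masses and speeds, using weights and rotation vector fields. In all these works the localization of the data provides the decay in time on which the proof rests.

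\subsubsection{Data without decay}
Schottdorf~\cite{Sc} proved scattering for small Sobolev data when there is a single speed and the masses are nonresonant. In that case there are no quadratic resonances. For related resonant systems, scattering is known with radial symmetry~\cite{GNW,BC} or some angular regularity~\cite{CH}. For the Zakharov system in dimension 3, the problem in translation invariant spaces is listed as open in~\cite{CN}.

The work closest to ours in spirit is that of Bejenaru, Borges and Chan~\cite{BBC}. They solve the Schr\"odinger equation with nonlinearity $u^2$ in $\dot H^{-1/2}(\R^3)$, by transferring trilinear restriction estimates to $V^2$. In their problem, three resonant waves with nonzero frequencies are always transversal. This fails for~\eqref{KG}.

\subsection{Space-time resonances}

Choose three dispersion relations $\omega_1,\omega_2,\omega_3$ among the $\pm\sqrt{m_k^2+c_k^2|\xi|^2}$, and write $m_j,c_j$ for the parameters of $\omega_j$. On $\Xi=\{\xi_1+\xi_2+\xi_3=0\}$, the phase and the group velocities are
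$$
\phi=\sum_j\omega_j(\xi_j),\qquad v_j=\nabla\omega_j(\xi_j)=a_j\xi_j,\qquad a_j=c_j^2/\omega_j(\xi_j).
$$
The time resonant set is $\mathcal T=\{\phi=0\}$. The space-time resonant set $\mathcal R$ of~\cite{GMS,G} consists of the points of $\mathcal T$ where two of the $v_j$ agree. The transversality of the three waves is measured by
\begin{equation}\label{E}
E=(v_2-v_1)\times(v_3-v_1)=\sigma\,\xi_1\times\xi_2,\qquad \sigma=a_1a_2a_3\sum_j\frac{\omega_j}{c_j^2}.
\end{equation}
It degenerates at all collinear resonances, and in particular on $\mathcal R$.

\subsection{Notations}

\begin{itemize}
\item $C$ is a large constant and $\gamma>0$ a small one. They depend only on the masses and speeds, and may change from line to line. Powers of $2\pi$ are ignored. ``All derivatives'' means up to a fixed large order.
\item $N,M,L,T,\theta,\vartheta,\Theta$ are powers of $2$. The $P_N$, $N\ge1$, are inhomogeneous Littlewood-Paley projections.
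\item $\chi\in\mathcal C_0^\infty(-2,2)$ is even and equals $1$ on $[-1,1]$, and $\psi(x)=\chi(x)-\chi(4x)$.
\item A profile $g_j(t)\in L^2$ defines the wave $u_j=e^{it\omega_j(D)}g_j$. The wave is \emph{free} if $g_j$ is constant.
\item An \emph{$n$-step function} is $\sum_{l\le n}1_{I_l}(t)h_l$, with disjoint bounded intervals $I_l$ and $\|h_l\|_2\le1$.
\item For a symbol $p$ on $\Xi$, we set $\widehat{T_p(f,g)}(-\xi_3)=\int p\,\widehat f(\xi_1)\widehat g(\xi_2)\,d\xi_1$ and
$$
\Lambda_p(g_1,g_2,g_3)=\iint T_p(u_1,u_2)\,u_3\,dx\,dt=\int\!\!\int_\Xi p\,e^{it\phi}\prod_j\widehat{g_j}(t,\xi_j)\,dt.
$$
\end{itemize}

\section{Main result and ideas of the proof}

\subsection{Nondegeneracy of resonances}

\begin{df}\label{ND}
The system is \emph{nondegenerate} if, for every triple of dispersion relations and at every point of $\mathcal T$:

(i) $\sum_j\omega_j/c_j^2\neq0$;

(ii) if one frequency vanishes, the other two velocities are different.
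\end{df}

\begin{lem}\label{equal}
If the masses are equal, the system is nondegenerate for all speeds.
\end{lem}

This is proved in the Appendix.

\subsection{The main theorem}

\begin{thm}\label{main}
Assume that the masses are equal or, more generally, that~\eqref{KG} is nondegenerate. There is $s_0$ such that for every $s\ge s_0$ the following holds. If $\varepsilon=\|u_0\|_{H^s}+\|\dot u_0\|_{H^{s-1}}$ is small enough, then~\eqref{KG} has a unique global solution in $\mathcal C(\R,H^s)\cap\mathcal C^1(\R,H^{s-1})$, and
$$
\|u\|_{L^\infty H^s}+\|\partial_tu\|_{L^\infty H^{s-1}}+\|u\|_{L^{8/3}W^{s-1,4}}\lesssim\varepsilon .
$$
Moreover there are solutions $U_\pm$ of the linear system such that
$$
\|u-U_\pm\|_{H^s}+\|\partial_t(u-U_\pm)\|_{H^{s-1}}\longrightarrow0\qquad\text{as }t\to\pm\infty.
$$
\end{thm}

For the system of~\cite{G}, this removes both the weights and the separation condition. The Strichartz bound takes the place of a pointwise decay rate, which is false for Sobolev data even for the linear flow. Unlike~\cite{IP,D}, we do not allow derivatives in the nonlinearity. We do not optimize $s_0$, and we make no claim for degenerate systems.

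\subsection{Ideas of the proof}

\subsubsection{Counting steps}
As in the theory of $U^p$ and $V^p$ spaces~\cite{HHK}, we approximate profiles by step functions. It would be enough to bound $\Lambda$ by $n^{1/2-\gamma}$ when two waves are free and the third has $n$ steps.

\subsubsection{One scale}
We decompose according to the distance $\theta$ to the collinear resonances and rescale, in the manner of~\cite{TVV}. A $TT^*$ argument leads to the correlation of two interactions a time $T$ apart. We pair the four waves crosswise, as in the bilinear restriction arguments of Wolff and Tao~\cite{W,T}. The correlation then becomes a linear oscillatory integral operator. Schur's test bounds it uniformly in $T$, which is a convolution estimate of the type of~\cite{BHT}. H\"ormander's theorem gives decay in $T$, and this decay yields the gain in $n$.

\subsubsection{Summing the scales}
The problem is critical, so no power of $\theta$ is gained. We split the data into atoms, each of which is active at only one scale. The summation is modelled on Keel and Tao~\cite{KT}, with Hausdorff content in place of measure.

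\subsubsection{The space-time resonances}
Near $\mathcal R$, two waves travel together and keep emitting the third. For the emitted wave we only obtain $n^{1/2+\epsilon}$. We therefore add to the norm the pairing which this bound fails to control, and propagate it by a quadrilinear estimate. That estimate uses mixed norms along rays, in the spirit of Tataru's adapted frames~\cite{Ta}.

\section{Examination of the resonances}

\subsection{Duhamel's formula}

Write $u^k=\sum_\omega e^{it\omega(D)}g_\omega$, where $\omega=\pm\sqrt{m_k^2+c_k^2|\xi|^2}$ and $2g_\omega=e^{-it\omega(D)}(u^k+(i\omega(D))^{-1}\partial_tu^k)$. Then
\begin{equation}\label{duh}
g_\omega(t)=g_\omega(0)+\int_0^t\frac{e^{-it'\omega(D)}}{2i\omega(D)}Q^k(u)\,dt'.
\end{equation}
Each quadratic term corresponds to a triple of dispersion relations, namely those of the two inputs and $-\omega$. We denote by $\mathcal D_p$ such a term with a symbol $p$ inserted. By duality, a sum of norms of $n$ increments of $\mathcal D_p$ is estimated by $\Lambda_p$, with $\omega(D)^{-1}$ times an $n$-step function in the output slot.

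\subsection{Quadratic resonances}

The two lemmas of this section are proved in the Appendix.

\begin{lem}\label{geom}
The set $\mathcal R$ is a finite union of spheres $\{(\rho_1e,\rho_2e,\rho_3e):e\in\mathbb S^2\}$, with all $\rho_j\ne0$. There is a partition of unity on $\Xi$ by cut-offs $\zeta$ of three kinds:

(a) finitely many smooth \emph{resonant cut-offs}, each supported as close as we wish to one of these spheres;

(b) finitely many other $\mathcal C_0^\infty$ functions;

(c) products of the symbols of $P_{N_1},P_{N_2},P_{N_3}$, with $\max N_j$ large.

\noindent Set $N=M=1$ in cases (a) and (b), and $N=\max N_j$, $M=\min N_j$ in case (c). For each $\zeta$ one can renumber the waves and find $2\le L\le CM^C$ such that, on $\supp\zeta\cap\{|\phi|\le1/L\}$ and for $j=1,2$,
\begin{equation}\label{G1}
|\xi_3|\le L,\quad \frac NL\le|\xi_j|\le LN,\quad |v_3-v_j|\ge\frac1L,\quad |v_1-v_2|\le\frac LN,\quad |\sigma|\ge\frac1{LN^2}.
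\end{equation}
In case (a), $v_1=v_2$ on the sphere. In cases (b) and (c), we also have
\begin{equation}\label{G2}
|v_1-v_2|\ge1/(LN^3).
\end{equation}
\end{lem}

We always use this numbering, so the output may be any of the three waves. We set $K=LN$.

\subsection{The cut-off functions}

Let $d=|\xi_1\times\xi_3|/|\xi_1|$ and $\theta_0=1/L$. For $\theta\le\theta_0$ define
$$
p^{\tr}_\theta=\chi\Big(\frac{4\phi}{\theta^2}\Big)\psi\Big(\frac{d^2}{\theta^2}\Big),\qquad
p^{\nr}_\theta=\psi\Big(\frac{\phi}{\theta^2}\Big)\chi\Big(\frac{d^2}{\theta^2}\Big),\qquad
p_\infty=1-\chi\Big(\frac\phi{\theta_0^2}\Big),
$$
and add $\chi(\phi/\theta_0^2)(1-\chi(d^2/\theta_0^2))$ to $p^{\tr}_{\theta_0}$. Then $1=p_\infty+\sum_\theta(p_\theta^{\tr}+p_\theta^{\nr})$ almost everywhere. If $p_\theta$ is either of the two symbols, then $|\phi|\le2\theta^2$ and $d\le L^2\theta$ on $\supp\zeta p_\theta$. In the transversal case $p_\theta^{\tr}$, also $d\ge\theta/2$.

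For a resonant cut-off $\zeta$ we set
$$
b=\zeta\sum_\theta p_\theta^{\nr}.
$$
The symbols $\zeta-b$, and the cut-offs of kinds (b) and (c), are called \emph{good}.

\subsection{Boxes and rescaling}

Given a unit vector $e$, let $S=\operatorname{diag}(\theta,1,1)$ in an orthonormal basis starting with $e$. A \emph{box} of size $\epsilon$ and axis $e$ is a set $\{\xi^0+\theta Sz:|z|\le\epsilon\}$. We call $z$ the rescaled variable.

\begin{lem}\label{boxes}
Let $p=\zeta p_\theta$ and $0<\epsilon\le1$. There are triples $\tau=(\tau_1,\tau_2,\tau_3)$ of boxes of size $\epsilon$, with a common axis $e_\tau$ and centered at a point $\xi^0\in\supp p$, and functions $\pi_\tau$ supported in $\tau$, such that:
\begin{itemize}
\item $\sum_\tau\pi_\tau=1$ on $\supp p$, and all rescaled derivatives of $\pi_\tau$ are $O((L/\epsilon)^C)$;
\item the components orthogonal to $e_\tau$ of the frequencies in $\tau$ are $O(L^C\theta)$;
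\item fixed dilates of the $\tau_1$ overlap at most $(L/\epsilon)^C$ times, and so do those of the $\tau_2$.
\end{itemize}
\end{lem}

Nothing is claimed about the overlap of the $\tau_3$. We rescale the frequencies in $\tau$ as above, and time by $\theta^2$. With $L^2$ normalization this preserves $\Lambda$. The dispersion relations become
$$
\Omega_j(z)=\theta^{-2}\big[\omega_j(\xi_j^0+\theta Sz)-\omega_j(\xi^0_j)+\phi(\xi^0)/3\big],
$$
with $V_j=\nabla\Omega_j=\theta^{-1}Sv_j$ and $\Omega_j''=S\omega_j''S$. Since $v_j=a_j\xi_j$, the $\Omega_j$ and all their derivatives are $O(L^C)$. In addition,
\begin{equation}\label{flat}
V_2-V_1\ \text{ and the derivatives of order }\ge2\text{ of }\Omega_1,\Omega_2\ \text{ are }O(L^C/N).
\end{equation}
We have $\omega_j''=a_j(I-v_j\otimes v_j/c_j^2)$ and $E\perp v_j$. Hence $\widetilde E=(V_2-V_1)\times(V_3-V_1)=\theta^{-1}S^{-1}E$ satisfies $\Omega_1''(\widetilde E,\widetilde E)=a_1|E|^2/\theta^2$. If $p_\theta=p_\theta^{\tr}$, then~\eqref{E} and~\eqref{G1} give, at the center of $\tau$,
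\begin{equation}\label{det5}
|\widetilde E|\ge L^{-C}N^{-1},\qquad|\Omega_1''(\widetilde E,\widetilde E)|\ge L^{-C}N^{-3}.
\end{equation}
Since $\omega_1''$ is definite, its adjugate satisfies
\begin{equation}\label{det4}
\adj\Omega_1''(V_j-V_1,V_j-V_1)=\adj\omega_1''(v_j-v_1,v_j-v_1)\ge K^{-C}|v_j-v_1|^2.
\end{equation}
All these statements remain true if the waves 1 and 2 are exchanged.

\section{Proof of the main theorem}

\subsection{The a priori estimates}

\begin{prop}\label{tri}
Let two of $g_1,g_2,g_3$ be constant with $L^2$ norm at most $1$, and let the third be an $n$-step function.

(i) If $p$ is good, then $|\Lambda_p|\lesssim N^{1-\gamma}M^Cn^{1/2-\gamma}$.

(ii) If the step function is $g_1$ or $g_2$, then $|\Lambda_b|\lesssim n^{1/2-\gamma}$. If it is $g_3$, then $|\Lambda_b|\lesssim_\epsilon n^{1/2+\epsilon}$ for all $\epsilon>0$.
\end{prop}

Fix $\varphi\in\mathcal C_0^\infty(0,1)$, nonnegative with integral $1$. Let $\varphi_I$ be its rescaling to an interval $I$, still with integral $1$.

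\begin{prop}\label{quad}
Let $g_j$ be $n_j$-step functions, $j=1,2$, and let $w=\mathcal D_b(g_1,g_2)$. Partition $[0,T)$ into finitely many intervals $I$ on which $g_1,g_2$ are constant, and set $w^\flat=\sum_I1_I\int\varphi_Iw$. Let $\zeta'$ be a resonant cut-off of a triple with $\omega_3'=-\omega_3$, and let $g_j'$ be $n_j'$-step functions supported in $[0,T)$. Then
$$
|\Lambda_{\zeta'}(g_1',g_2',w-w^\flat)|\lesssim(n_1n_2n_1'n_2')^{1/2-\gamma}.
$$
\end{prop}

These are proved in Sections~\ref{sectri} and~\ref{secquad}. We first deduce the theorem.

\subsection{From one step function to three}

Let each $g_j$ be an $n_j$-step function. We claim that, for some $\delta\in(0,1/8)$,
\begin{equation}\label{good}
|\Lambda_p|\lesssim N^{1-\delta}M^C(n_1n_2n_3)^{\frac12-2\delta}\qquad\text{if $p$ is good}.
\end{equation}
If $p$ is $b$ or a resonant cut-off, and $n=\max(n_1,n_2)$, we claim that
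\begin{equation}\label{bad}
|\Lambda_p|\lesssim\begin{cases}(n_1n_2n_3)^{\frac12-2\delta}&\text{if }n_3\le10n,\\ n^{\frac12-\frac\delta2}\,n_3^{\frac12+\frac\delta2}&\text{if }n_3\ge n.\end{cases}
\end{equation}

We use the randomization argument of Marcinkiewicz and Zygmund. Suppose for instance that $n_2,n_3\lesssim n_1$. For $j=2,3$, replace $g_j=\sum_l1_{I_l^j}h_l^j$ by the constant $\sum_l\epsilon_l^jh_l^j$, with independent random signs. Multiply $g_1$ by both functions $\sum_l\epsilon_l^j1_{I_l^j}$. The expectation of the new form is the original form, and the new $g_1$ has $O(n_1)$ steps. So Proposition~\ref{tri} gives the factor $(n_2n_3)^{1/2}n_1^{1/2-\gamma}\lesssim(n_1n_2n_3)^{1/2-\gamma/3}$. This proves~\eqref{good} and the first line of~\eqref{bad}.

For the second line, cut time into $O(n)$ intervals on which $g_1,g_2$ are constant. They contain $k_i$ steps of $g_3$, with $\sum k_i\lesssim n_3$. Then $|\Lambda_p|\lesssim\sum k_i^{1/2+\delta/2}$, and H\"older's inequality concludes.

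We also take $2\delta$ smaller than the $\gamma$ of Proposition~\ref{quad}.

\subsection{The norm}

For $0<\alpha<1$ and a right continuous $g:[0,\infty)\to L^2$, let
$$
\|g\|_{W^\alpha}=\sup_t\|g(t)\|_2+\sup_n\ \sup_{t_1<t_1'\le t_2<\dots<t_n'}n^{-\alpha}\sum_{l\le n}\|g(t_l')-g(t_l)\|_2.
$$
Freeze $g$ anew each time it has moved by $2n^{\alpha-1}\|g\|_{W^\alpha}$. This happens fewer than $n$ times. Hence $g$ has a limit at infinity. Taking differences of these approximations, we also get on every bounded interval
\begin{equation}\label{dec}
g=\sum_{n\text{ dyadic}}O(n^{\alpha-1}\|g\|_{W^\alpha})\,g^{(n)},\qquad g^{(n)}\text{ a $2n$-step function}.
\end{equation}
Write $W^+=W^{1/2+\delta}$ and $W^-=W^{1/2-2\delta}$. For a profile $g$ with dispersion relation $\omega$, let
$$
[g]=\sup\frac{|\Lambda_\zeta(g_1,g_2,g)|}{(n_1n_2)^{1/2-2\delta}},\qquad
\|g\|_X=\Big(\sum_NN^{2s}\|P_Ng\|_{W^+}^2\Big)^{1/2}+[g].
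$$
The supremum is over all resonant cut-offs of triples with $\omega_3=\omega$, and all $n_j$-step functions $g_j$. Continuous profiles with finite norm form a Banach space $X$.

Insert~\eqref{dec} in~\eqref{bad}. The terms with $n_3\le n$ sum to $O((n_1n_2)^{1/2-2\delta})$, and the others to $O(n^{1/2-2\delta})$. Thus
\begin{equation}\label{emb}
[g]\lesssim\|g\|_{W^-}.
\end{equation}

\subsection{From the a priori estimates to the theorem}

We show that the quadratic terms of~\eqref{duh} map $X\times X$ to $X$. Let both inputs have norm $1$.

\medskip\noindent\underline{Good symbols.}
Let the inputs have frequencies $N',N''$, and the output frequency $N'''$. By~\eqref{dec} and~\eqref{good}, the map $W^+\times W^+\to W^-$ has norm $O(N^{1-\delta}M^C/N''')$. The two largest frequencies are comparable. Hence these bounds can be summed with the weights defining $X$ if $s\ge s_0=C+2$. The seminorm is controlled by~\eqref{emb}.

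\medskip\noindent\underline{Resonant cut-offs, with output 1 or 2.}
One input is $g_3$. Decompose the other by~\eqref{dec} and use the definition of $[g_3]$. The output is bounded in $W^-$ and has bounded frequency, so it is bounded in $X$.

\medskip\noindent\underline{The symbol $b$, with output 3.}
Decompose both inputs and test against an $n_3$-step function. By~\eqref{bad}, the terms with $n\ge n_3$ contribute $O(n_3^{1/2-2\delta})$. The others contribute at most
$$
\sum_{n\le n_3}n^{\delta/2}n_3^{1/2+\delta/2}\lesssim n_3^{1/2+\delta}.
$$
This is the bound in $W^+$.

For the seminorm, it is enough by~\eqref{dec} to prove $[w]\lesssim(n_1n_2)^{1/2-2\delta}$ for step inputs. Choose the partition of Proposition~\ref{quad} with at most $5n$ intervals. That proposition handles $w-w^\flat$. Extend $w^\flat$ by its last value. It is an average of step functions which sample $w$ once in each interval. So its $W^-$ norm only involves sums of at most $5n$ increments of $w$. The first line of~\eqref{bad} gives $\|w^\flat\|_{W^-}\lesssim(n_1n_2)^{1/2-2\delta}$, and~\eqref{emb} applies.

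\medskip\noindent\underline{Higher order terms.}
By~\eqref{dec} and the Strichartz estimate~\eqref{str}, the norm of $X$ controls $u$ in $L^{8/3}W^{s-1,4}\subset L^{8/3}L^8$. Let $R$ be the part of $Q$ which vanishes to third order. For small $u$, the standard product and composition laws give
$$
\|R(u)\|_{L^{4/3}W^{s,4/3}}\lesssim\|u\|_{L^{8/3}L^8}^2\|u\|_{L^\infty H^s},
$$
and the corresponding bound for differences. If $h$ is an $n$-step function, then~\eqref{str} and Bernstein's inequality give $\|e^{it\omega(D)}\omega(D)^{-1}P_Nh\|_{L^4_{t,x}}\lesssim N^{-1/3}n^{1/4}$. So the piece of frequency $N$ of this Duhamel term is bounded in $W^{1/4}\subset W^-$, with a factor $N^{-s-1/3}$. The term is therefore bounded in $X$.

\medskip
Constant profiles have norm $O(\varepsilon)$ by~\eqref{emb}. Thus~\eqref{duh} is a contraction on a ball of radius $O(\varepsilon)$ in the subspace $g_{-\omega}=\overline{g_\omega}$. Each $P_Ng_\omega$ has a limit at infinity, so $g_\omega$ converges in $H^s$ by dominated convergence. This is scattering. Negative times are symmetric, and uniqueness follows from the local theory. Theorem~\ref{main} is proved.

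\section{Proof of the trilinear estimate}\label{sectri}

A step function $g=\sum1_{I_l}h_l$ satisfies
\begin{equation}\label{shift}
\|g(\cdot+t)-g\|_{L^qL^2}^q\lesssim|t|\sum_l\|h_l\|_2^q .
\end{equation}
A factor $F(\phi)$ in the symbol amounts to convolving the step function in time with $\check F$.

\subsection{The term away from $\mathcal T$}

Consider $\zeta p_\infty$. In cases (a) and (b), a Fourier series reduces $\zeta$ to a product of multipliers. The factor $p_\infty$ turns $g$ into a function of norm $O(L^Cn^{4/9})$ in $L^{9/4}L^2$, by~\eqref{shift}. Estimate the two free waves in $L^{18/5}L^{54/17}$ by~\eqref{str}. Apply Bernstein's inequality to the wave of lowest frequency, and then H\"older's inequality. This gives
$$
|\Lambda_{\zeta p_\infty}|\lesssim L^CN^{25/27}n^{4/9},
$$
which is enough.

\subsection{Reduction to one scale}

We use the atoms of Section~\ref{secatoms}: angular atoms for the waves 1 and 2, and ordinary atoms for the wave 3. Let $\lambda(x)=\min(x,1/x)$. For $p=\zeta p_\theta$ we shall prove
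\begin{subequations}
\begin{align}
|\Lambda_p|&\lesssim L^CN^{3/4}n^{1/2},\label{A}\\
|\Lambda_p|&\lesssim K^Cn^{7/16},\label{B}\\
|\Lambda_p|&\lesssim K^Cn\,\lambda(\theta/\Theta)^\gamma.\label{C}
\end{align}
\end{subequations}
In~\eqref{B} we exclude the \emph{exceptional case}, where $\zeta$ is resonant, $p_\theta=p_\theta^{\nr}$, and the step function is $g_3$. In~\eqref{C} we assume that $\theta\le L^{-C}$ and that one of the constant profiles is an atom of scale $\Theta$.

Suppose that the two constant profiles are atoms of scales $\Theta,\Theta'$. Take a geometric mean, with a small weight on~\eqref{B} and a much smaller weight on the two versions of~\eqref{C}. This gives
$$
|\Lambda_p|\lesssim L^CN^{1-\gamma}n^{1/2-\gamma}\lambda(\theta/\Theta)^\gamma\lambda(\theta/\Theta')^\gamma.
$$
By Lemma~\ref{atoms} and the Cauchy-Schwarz inequality, this can be summed over $\theta,\Theta,\Theta'$. The $O(\log L)$ scales $\theta>L^{-C}$ only need~\eqref{A} and~\eqref{B}. In the exceptional case we omit~\eqref{B} and obtain $n^{1/2+\epsilon}$. Proposition~\ref{tri} follows.

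\subsection{Localization and the $TT^*$ argument}

Apply Lemma~\ref{boxes}, and expand $\pi_\tau p$ in a Fourier series of the rescaled variables. If $p_\theta=p_\theta^{\nr}$, leave the factor $\psi(\phi/\theta^2)$ out of this expansion. That factor replaces the step function by an integrable superposition of its time translates. By~\eqref{shift}, the new profile has $L^2_{t,x}$ norm $O(\theta^{-1}(\sum\|h_l\|_2^2)^{1/2})$.

Up to a factor $(L/\epsilon)^C$, we must bound
$$
\sum_\tau\Big|\iint u_{1,\tau}u_{2,\tau}u_{3,\tau}\,dx\,dt\Big|.
$$
Here $u_{j,\tau}$ is a space translate of $P_{\tau_j}u_j$, and $P_{\tau_j}$ is a smooth projection adapted to $\tau_j$. The estimates below are uniform in these translations.

If $p_\theta=p_\theta^{\nr}$, take $\epsilon=1$ and estimate the free waves in $L^4_{t,x}$ by~\eqref{L4}. Summing in $\tau$ by Cauchy-Schwarz in the waves 1 and 2 proves~\eqref{A} in this case.

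For the other bounds we may assume by symmetry that $u_1$ is free. Write $\{2,3\}=\{j,k\}$, where $u_j$ is free. We first note that
\begin{equation}\label{Gn}
G:=\theta^{-2}\sum_\tau\|u_{2,\tau}u_{3,\tau}\|_{L^2_{t,x}}^2\lesssim(L/\epsilon)^CN\,n^{1/2}.
\end{equation}
To see this, use H\"older's inequality on each step, then~\eqref{L4} and $\sum_l\|u\|^2_{L^4(I_l\times\R^3)}\le n^{1/2}\|u\|_{L^4}^2$. If $j=2$, apply this to each $u_{2,\tau}$ and sum over $\tau$. If $j=3$, sum over $\tau$ first. This leaves $\sum_l\sup_\tau\|u_{3,\tau}\|^2_{L^4(I_l\times\R^3)}$, and we use~\eqref{L4} with a box depending on $l$.

Now fix $\tau$ and rescale. Let $f$ and $h(t)$ be the profiles of $u_{j,\tau}$ and $u_{k,\tau}$, and let $h_l$ now denote the localized steps. Apply Cauchy-Schwarz in the frequency of the wave 1, and expand the square. Decomposing dyadically in the difference of the two times gives
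$$
\Big|\iint u_{1,\tau}u_{2,\tau}u_{3,\tau}\Big|^2\le\|P_{\tau_1}g_1\|_2^2\sum_{T\ge1}B_T,
$$
where, for $T\ge2$,
\begin{equation}\label{BT}
B_T=\int\psi\Big(\frac{(t-s)^2}{T^2}\Big)\beta\,e^{i(t\phi_1-s\phi_2)}
\Big[\widehat f(\eta)\overline{\widehat h(s,\eta-z)}\Big]\Big[\widehat h(t,\eta')\overline{\widehat f(\eta'+z)}\Big].
\end{equation}
For $T=1$, $\psi$ is replaced by $\chi$. The integral is over $t,s,\eta,\eta',z$. The smooth function $\beta(\eta,\eta',z)$ confines all frequencies to fixed dilates of their boxes, and
\begin{align*}
\phi_1&=\Omega_1(-\eta-\eta')+\Omega_j(\eta)+\Omega_k(\eta'),\\
\phi_2&=\Omega_1(-\eta-\eta')+\Omega_j(\eta'+z)+\Omega_k(\eta-z).
\end{align*}
Schur's test in time gives $\sum_\tau|B_T|\lesssim TG$. The next lemma handles large $T$.

\begin{lem}\label{corr}
Let $T\ge2$ and $\mathcal N=\|f\|_2^2\sum_l\|h_l\|_2^2$.

(i) Let $p_\theta=p_\theta^{\nr}$, outside the exceptional case, and let $\epsilon=K^{-C}$. Then $|B_T|\lesssim K^CT^{-1}\mathcal N$.

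(ii) Let $p_\theta=p_\theta^{\tr}$ and $\epsilon=L^{-C}$. Then $|B_T|\lesssim L^CA_T\log^2(2T)\,\mathcal N$, where $A_T=\min(N,K^CT^{-1/2})$.
\end{lem}

Since the $\tau_2$ have bounded overlap, $\sum_\tau\mathcal N\lesssim(L/\epsilon)^Cn$. In case (ii), summing in $T$ gives $|\Lambda_p|^2\lesssim L^CN\log^3(2K)\,n$. This completes the proof of~\eqref{A}. In both cases,
\begin{equation}\label{GG}
|\Lambda_p|^2\lesssim K^C\sum_T\min(TG,T^{-1/3}n)\lesssim K^CG^{1/4}n^{3/4}.
\end{equation}
Together with~\eqref{Gn}, this proves~\eqref{B}.

\subsection{Proof of Lemma~\ref{corr}}

A partition of unity in $t$ writes the time cut-off in~\eqref{BT} as
$$
\sum_{t_0\in T\mathbb Z}\Gamma\Big(\frac{t-t_0}T,\frac{s-t_0}T\Big),
$$
where $\Gamma\in\mathcal C_0^\infty((-3,3)^2)$ is supported in $|t-s|\ge1/2$. Let $B_{T,t_0}$ be the corresponding terms, and call $(t_0-3T,t_0+3T)$ a window. Translating both times by $t_0$ multiplies the integrand by $e^{it_0\Psi(\eta)}e^{-it_0\Psi'(\eta')}$, where
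$$
\Psi=\Omega_j(\eta)-\Omega_k(\eta-z),\qquad\Psi'=\Omega_j(\eta'+z)-\Omega_k(\eta').
$$
We fix $z$ and regard~\eqref{BT} as a bilinear form in the two brackets. Afterwards we integrate in $z$ by Cauchy-Schwarz.

\medskip\noindent\underline{Assertion (i).}
Consider the mixed Hessian of $t\phi_1-s\phi_2$ with respect to $(\eta,s)$ and $(\eta',t)$. Its determinant is
$$
\pm(t-s)^2\adj\Omega_1''\big(V_j(\eta)-V_1,\,V_j(\eta'+z)-V_1\big).
$$
By~\eqref{G1}, \eqref{G2}, \eqref{det4} and the choice of $\epsilon$, the last factor is at least $K^{-C}$. After rescaling $t,s$ by $T$, Lemma~\ref{horm} in dimension 4 gives the operator norm $K^CT\cdot T^{-2}$ on each window. Summing over the windows gives $|B_T|\lesssim K^CT^{-1}\|f\|_2^2\|h\|^2_{L^2_{t,x}}\lesssim K^CT^{-1}\mathcal N$.

\medskip\noindent\underline{Assertion (ii), the operator bound.}
Suppose first that $h(t)$ and $h(s)$ are replaced by $e^{it\alpha}$ and $e^{is\alpha'}$ times fixed functions. The kernel for $t_0=0$ is
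$$
\mathcal K(\eta,\eta')=T^2\iint\beta\,\Gamma(t,s)\,e^{iT[t(\phi_1+\alpha)-s(\phi_2+\alpha')]}\,dt\,ds.
$$
We claim that its operator norm on $L^2$ satisfies, uniformly in $\alpha,\alpha',z$,
\begin{equation}\label{op}
\|\mathcal K\|\lesssim L^CA_T.
\end{equation}
The proof applies to any amplitude with the same support as $\beta\Gamma$ and derivatives $O(L^C)$.

The gradients of $\phi_1$ and $\phi_2$, in $\eta$ or in $\eta'$, are $V_2-V_1$ and $V_3-V_1$ in some order. By~\eqref{flat}, their cross product is within $L^C\epsilon/N$ of the central value $\pm\widetilde E$. This holds even if each $V_i$ is evaluated at a different point of its box.

By~\eqref{det5}, the map $\eta\mapsto(\phi_1,\phi_2,\eta\cdot\widetilde E/|\widetilde E|)$ then has Jacobian at least $L^{-C}/N$. It is injective, since averages of its differential along segments are invertible too. The same holds in $\eta'$. Moreover
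$$
|\mathcal K|\lesssim L^CT^2\langle T(\phi_1+\alpha)\rangle^{-4}\langle T(\phi_2+\alpha')\rangle^{-4}.
$$
So Schur's test gives $\|\mathcal K\|\lesssim L^CN$. The same pointwise bound gives
\begin{equation}\label{tail}
\|\mathcal K\|\lesssim L^C\big(T(|\alpha|+|\alpha'|)\big)^{-2}\qquad\text{if }|\alpha|+|\alpha'|\ge L^C.
\end{equation}

To obtain decay, we add variables. Write $(t,s)=y+y'$ with $y,y'\in\R^2$. Insert a bump function of $y$ with integral $1$, and a bump function of $y'$ equal to $1$ on a large ball. The form defined by $\mathcal K$ becomes $T^2$ times an oscillatory form on $L^2(\R^5)$, in the variables $(\eta,y)$ and $(\eta',y')$. The factors containing $\alpha,\alpha'$ are absorbed in the test functions. The mixed Hessian is
$$
\begin{pmatrix}(t-s)\Omega_1''&\nabla_\eta\phi_1&-\nabla_\eta\phi_2\\ \nabla_{\eta'}\phi_1^{\,T}&0&0\\ -\nabla_{\eta'}\phi_2^{\,T}&0&0\end{pmatrix}.
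$$
Its determinant is $\pm(t-s)\,\Omega_1''(\nabla_\eta\phi_1\times\nabla_\eta\phi_2,\nabla_{\eta'}\phi_1\times\nabla_{\eta'}\phi_2)$. The last factor differs from $\pm\Omega_1''(\widetilde E,\widetilde E)$ by $O(L^C\epsilon N^{-3})$. By~\eqref{det5}, the determinant has modulus at least $K^{-C}$. Lemma~\ref{horm} gives $\|\mathcal K\|\lesssim K^CT^{2-5/2}$, and~\eqref{op} is proved.

\medskip\noindent\underline{Windows inside a step.}
Here $h=h_l$ is constant, and we must sum over $t_0$. Since $|V_2-V_3|\ge1/L$ at the center, there is a unit vector $e_0$ along which $\Psi$ and $\Psi'$ have derivative at least $1/(2L)$. Let $J=1+T^{-1}e_0\cdot\nabla$. Applying the transpose of $J$ to $\mathcal K$, in both variables, only changes the amplitude. Thus~\eqref{op} bounds the form by $L^CA_T$ times the $L^2$ norms of $J^{-1}$ applied to each of the two modulated brackets. Now
$$
J^{-1}(e^{it_0\Psi}F)(\eta)=\int_0^\infty e^{-r}(e^{it_0\Psi}F)(\eta-re_0/T)\,dr.
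$$
Cut this integral into intervals of length $L^{-C}$, and change variable to $T\Psi$ on each. Bessel's inequality in $t_0/T\in\mathbb Z$, followed by integration in $\eta$, gives
$$
\sum_{t_0}\|J^{-1}(e^{it_0\Psi}F)\|_2^2\lesssim L^C\|F\|_2^2.
$$
The same holds for $\Psi'$. Hence the windows inside $I_l$ contribute $O(L^CA_T\|f\|_2^2\|h_l\|_2^2)$.

\medskip\noindent\underline{The other windows.}
Restrict $h$ to such a window, and let $H$ be the sum of $\|h_l\|_2^2$ over the steps which meet it. Let $\widetilde h(\alpha)$ be the Fourier transform in time of the restriction. By~\eqref{shift} and Plancherel's theorem, $\int\|\widetilde h(\alpha)\|_2\,d\alpha\lesssim H^{1/2}$ on each dyadic range of $\alpha$, and also on $|\alpha|\le1/T$. So~\eqref{op} and~\eqref{tail} give
$$
|B_{T,t_0}|\lesssim L^CA_T\log^2(2T)\|f\|_2^2H.
$$
Each $I_l$ meets only $O(1)$ windows which it does not contain. Summing proves (ii).\qed

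\subsection{The gain for atoms}

It remains to prove~\eqref{C}. By the triangle inequality we may take $n=1$. Then the three waves are free, apart from a factor $1_I$ which can be attached to any of them. We have $|\Lambda_p|\lesssim K^CG^{1/8}$, where $G$ is now computed with free waves. For $p_\theta^{\tr}$ this follows from~\eqref{GG}. For $p_\theta^{\nr}$, attach $1_I$ to the wave 1 and use Cauchy-Schwarz.

Let $g_2,g_3$ be atoms of scales $\Theta_2,\Theta_3$, and let $\mu_j=|\widehat{g_j}|^2d\xi$. We do not distinguish between boxes and their fixed dilates. Since $\theta\le L^{-C}$, the function $\omega_2(\xi_2)+\omega_3(\xi-\xi_2)$ has derivative of size at least $1/(2L)$ along $e_\tau$, and also along rays from the origin. Apply~\eqref{bil}, projecting the level sets along $e_\tau$ or radially. This gives
$$
G\lesssim K^C\min\Big(1,\frac{\Theta_2}\theta,\frac{\Theta_3}\theta\Big)^2\Sigma,\qquad\Sigma=\sum_\tau\mu_2(\tau_2)\mu_3(\tau_3).
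$$
Each $\tau_3$ lies in a cube of side $O(\theta)$, so $\Sigma\lesssim K^C\min(1,\theta/\Theta_3)^2$.

When $\Theta_2>\theta$ we use C\'ordoba's $L^2$ argument. Let $\vartheta$ be $\theta$ plus the angle between the axes of $\tau$ and $\tau'$, viewed as lines. Then $\tau_3\cap\tau_3'$ is covered by $O(\vartheta/\theta)$ cubes of side $\theta^2/\vartheta$. Hence $\mu_3(\tau_3\cap\tau_3')\lesssim(\theta/\vartheta)(\theta/\Theta_3)^2$. Also, $\tau_2'$ lies within an angle $K^C\theta$ of its axis. By Cauchy-Schwarz in $L^2(\mu_3)$,
\begin{align*}
\Sigma^2&\le\sum_{\tau,\tau'}\mu_2(\tau_2)\mu_2(\tau_2')\mu_3(\tau_3\cap\tau_3')\\
&\lesssim K^C\Big(\frac\theta{\Theta_3}\Big)^2\sum_{\vartheta\ge\theta}\frac\theta\vartheta\min\Big(1,\frac\vartheta{\Theta_2}\Big)
\lesssim K^C\Big(\frac\theta{\Theta_3}\Big)^2\Big(\frac\theta{\Theta_2}\Big)^{1/2}.
\end{align*}
Thus $G\lesssim K^C\lambda(\theta/\Theta_j)^{1/4}$ for both $j=2$ and $j=3$. It follows that $|\Lambda_p|\lesssim K^C\lambda(\theta/\Theta_2)^\gamma\lambda(\theta/\Theta_3)^\gamma$. Summing over the atoms of one profile gives~\eqref{C} for the other. The wave 1 is symmetric to the wave 2. Proposition~\ref{tri} is proved.

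\section{Proof of the quadrilinear estimate}\label{secquad}

In this section all frequencies have size comparable to $1$. We write $\xi_j=\rho_je_j$, where $\rho_j$ is close to its value on the resonant sphere and the unit vectors $e_j$ are close to each other. Then $|e_i-e_j|\sim d$ for $i\ne j$. Primes refer to the second triple. We orient its sphere so that $\xi_3'=-\xi_3$ implies $e_3'=e_3$.

\subsection{Decomposition}

For $t\in I$ we have
$$
e^{-it\omega_3(D)}(w-w^\flat)(t)=\omega_3(D)^{-1}T_{b\,\widehat{k_0}(\phi)}(u_1(t),u_2(t)),
$$
up to a constant, where
$$
k_0(s)=1_{s>0}-\int_{t-s}^\infty\varphi_I .
$$
Split $b=\sum_{\vartheta,\mu}\zeta\,\psi(d^2/\vartheta^2)\,q_{\vartheta,\mu}(\phi)$ as follows. For $\mu=\vartheta$, $q_{\vartheta,\mu}$ is the sum of the $\psi(\cdot/\theta^2)$ with $\vartheta\le\theta\le\min(\theta_0,\sqrt\vartheta)$. Each remaining $\theta$ gives one term $q_{\vartheta,\mu}=\psi(\cdot/\mu)$, with $\mu=\theta^2>\vartheta$.

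Define $k$ by $\widehat k=q_{\vartheta,\mu}\widehat{k_0}$. Let $\nu=\vartheta^2$ if $\mu=\vartheta$, and $\nu=\mu$ otherwise. Then, uniformly in $t$ and $I$,
\begin{equation}\label{k}
|k(s)|\lesssim_A\langle\nu s\rangle^{-A}\qquad\text{for all }A.
\end{equation}
Indeed, $\check q_{\vartheta,\mu}$ is a difference of two $L^1$ normalized dilates of $\check\chi$, of width $O(1/\nu)$, and all its moments vanish. If $|I|\le1/\nu$, it is enough to note that $k_0$ is bounded and supported in $|s|\le|I|$. Otherwise treat the two terms of $k_0$ separately. The first satisfies~\eqref{k}, because $\check q_{\vartheta,\mu}$ has mean zero. The second is smooth at scale $|I|$ and locally constant for $|s|>|I|$. Its convolution is therefore $O((\nu|I|+\nu|s|)^{-A})$.

Split also $\zeta'=\sum_{\vartheta'}\zeta'\psi(d'^2/\vartheta'^2)$. Let $Z$ be the contribution of $(\vartheta,\mu,\vartheta')$ to the form, and let $R=\max(\vartheta/\vartheta',\vartheta'/\vartheta)$.

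Localize $(e_1,e_2)$ smoothly to pairs of caps $\kappa=(\kappa_1,\kappa_2)$. The caps have radius a small multiple of $\vartheta$, and lie at distance $\sim\vartheta$ from each other. Do the same for $\kappa'$ at scale $\vartheta'$. Then
$$
Z=\sum_{\kappa,\kappa'}\iint F_\kappa F'_{\kappa'}\,dx\,dt,
$$
where $F_\kappa$ and $F'_{\kappa'}$ are the localized pseudo-products. Only pairs at distance $O(\max(\vartheta,\vartheta'))$ contribute.

For such a pair, choose $e$ in one of the smaller caps. Write $x=(x_e,y)$ and $\xi=(r,\eta)$ in $\R e\oplus e^\perp$. Then $|\eta_j|\lesssim\vartheta$ and $|\eta_j'|\lesssim\vartheta'$. Let $P_{\kappa_j}$ be the sharp projection on the frequencies with $e_j\in\kappa_j$ and $\rho_j$ near its resonant value. Set
$$
U_j(t,y)=\|P_{\kappa_j}u_j(t,\cdot,y)\|_{L^2(dx_e)}.
$$

\subsection{Estimates along rays}

Let $\Phi_\vartheta(y)=\vartheta^2\langle\vartheta y\rangle^{-3}$. We claim that at each time, and for arbitrary inputs,
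\begin{equation}\label{ray}
\sup_{x_e}|F_\kappa|\lesssim(\Phi_\vartheta*U_1)(\Phi_\vartheta*U_2),\qquad
\int|F'_{\kappa'}|\,dx_e\lesssim(\Phi_{\vartheta'}*U'_1)(\Phi_{\vartheta'}*U'_2).
\end{equation}
The second bound holds because the symbol is smooth at scale $1$ in $r$ and at scale $\vartheta'$ in $\eta$.

For the first, cut $r_1$ and $r_2$ into intervals $J_1,J_2$ of length $\mu$. The symbol is supported in $|\phi|\lesssim\mu$, and the $\eta_j$ change $\phi$ by only $O(\vartheta^2)$. Moreover $\partial_{r_j}\phi=(v_j-v_3)\cdot e$ stays away from zero. So each interval has $O(1)$ partners.

On a pair of intervals, $\phi=\text{const}+\beta_1r_1+\beta_2r_2+O(\mu^2)$ with $|\beta_j|\sim1$. The error keeps this size under $\mu\partial_r$ and $\vartheta\partial_\eta$. Hence the localized symbol $e^{-is\phi}$ has a kernel bounded by $\langle\mu^2s\rangle^C$ times a product of two $L^1$ normalized bumps. These have width $1/\mu$ in $x_e$ and $1/\vartheta$ in $y$, and are translated by $s\beta_1e$ and $s\beta_2e$.

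By~\eqref{k}, $|k(s)|\langle\mu^2s\rangle^C\lesssim1$. Cauchy-Schwarz in $s$ therefore produces the $L^2(dx_e)$ norms of the two inputs. Finally, sum over the intervals by Cauchy-Schwarz and Plancherel in $x_e$. This proves~\eqref{ray}.

We also need a bilinear estimate for free waves $u_1,u_2$ with profiles supported over $\kappa_1,\kappa_2$. Suppose that every slice $r=\text{const}$ of one of the two Fourier supports is covered by sets of total diameter at most $\ell$. Then
\begin{equation}\label{slice}
\|U_1U_2\|^2_{L^2_{t,y}}\lesssim\frac\ell\vartheta\|g_1\|_2^2\|g_2\|_2^2,
\end{equation}
uniformly under translations of either wave. One can always take $\ell\sim\vartheta$.

Indeed, by Plancherel in $x_e$, the left side is an integral over $(r_1,r_2)$ of squared norms of products of two-dimensional waves. Their velocities are the projections on $e^\perp$ of $v_j=\omega_j'(\rho_j)e_j$. Both numbers $\omega_j'(\rho_j)$ are close to the same nonzero constant. So the velocities differ by $\gtrsim\vartheta$ in a fixed direction, provided the resonant cut-offs have small enough support. Now~\eqref{bil} gives~\eqref{slice}. The same holds for the primed waves.

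\subsection{Summation}

By Lemma~\ref{atoms} and convexity, we may first assume that the values of each of the four step functions are $c_l$ times angular atoms of a single scale $\Theta$. The scale and the sequence $c$ depend on the function. Let $\Pi_q$ be the product of the four norms $\|c\|_{\ell^q}$. We claim that
\begin{subequations}
\begin{align}
|Z|&\lesssim R^C\,\Pi_4,\label{Z1}\\
|Z|&\lesssim R^{-1/2}\,\Pi_2,\label{Z2}\\
|Z|&\lesssim R^C\lambda(\vartheta/\Theta)^{1/4}\,\Pi_2\quad\text{for each of the four scales }\Theta,\label{Z3}\\
|Z|&\lesssim(\vartheta/\mu)^{1/3}\,\Pi_2.\label{Z4}
\end{align}
\end{subequations}
In all cases we bound each term by $\|F_\kappa\|_{L^2_{t,y}L^\infty_{x_e}}\|F'_{\kappa'}\|_{L^2_{t,y}L^1_{x_e}}$.

\medskip\noindent\underline{Proof of~\eqref{Z1}.}
The two-dimensional Strichartz estimate and Minkowski's inequality give $\|U_j\|^4_{L^4_{t,y}}\lesssim\sum_l\|P_{\kappa_j}h_l\|_2^4$. Use~\eqref{ray} and H\"older's inequality, noting that each cap has $O(R^2)$ partners.

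\medskip\noindent\underline{Proof of~\eqref{Z2}.}
Sum~\eqref{slice} over pairs of steps. This bounds each term by the product of the four quantities $A_\kappa=(\sum_l\|P_\kappa h_l\|_2^2)^{1/2}$. The sum of these products over $\kappa,\kappa'$ is $O(\Pi_2)$.

The output of the finer pair has $|\eta|\lesssim\ell=\min(\vartheta,\vartheta')$. Cut the two inputs of the coarser pair into squares of side $\ell$ in $\eta$. Each square has only $O(1)$ partners which contribute. Applying~\eqref{ray} and~\eqref{slice} to these pieces gains $R^{-1/2}$.

\medskip\noindent\underline{Proof of~\eqref{Z3}.}
If $\Theta\le\vartheta$, use~\eqref{slice} with $\ell\sim\Theta$. If $\Theta>\vartheta$, sum over the caps by H\"older's inequality in $\ell^4$. The definition of an atom gives $\sup_\kappa A_\kappa\lesssim(R\vartheta/\Theta)^{1/2}\|c\|_{\ell^2}$, and we interpolate with the $\ell^2$ bound.

\medskip\noindent\underline{Proof of~\eqref{Z4}.}
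We may assume $\mu>\vartheta$. By~\eqref{k}, the kernel attached to $J_1,J_2$ has $L^1$ norm $O(1/\mu)$. Apply Bernstein's inequality in $x_e$ to the output, and from $L^3$ to $L^4$ to each input. At fixed time this gives
$$
\|F_\kappa\|_{L^2_yL^\infty_{x_e}}\lesssim\mu^{-1/2}(\mu\vartheta^2)^{1/6}\sum_{J_1\sim J_2}\|P_{J_1}P_{\kappa_1}u_1\|_3\|P_{J_2}P_{\kappa_2}u_2\|_3,
$$
where the sum is over partners. Conclude with~\eqref{str} in $L^4L^3$, on each pair of steps.

\medskip
Take a geometric mean of these bounds, with small weights on~\eqref{Z1} and~\eqref{Z3}. For some $\epsilon>0$,
$$
|Z|\lesssim R^{-\gamma}(\vartheta/\mu)^\gamma\prod\lambda(\vartheta/\Theta)^\gamma\,\|c_\Theta\|_{\ell^2}^{1-\epsilon}\|c_\Theta\|_{\ell^4}^\epsilon,
$$
where the product is over the four functions. The sums over $\vartheta'$ and $\mu$ converge. By the inequalities of Young and H\"older, the sum over $\vartheta$ and the four scales is at most
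$$
\prod\big\|\,\|c_\Theta\|_{\ell^2}^{1-\epsilon}\|c_\Theta\|_{\ell^4}^\epsilon\big\|_{\ell^4_\Theta}\lesssim(n_1n_2n_1'n_2')^{\frac12-\frac\epsilon4}.
$$
Here we used $\sum_\Theta c_{l,\Theta}^2\lesssim1$ for each step $l$. Proposition~\ref{quad} is proved.

\section{Auxiliary tools}

\subsection{Estimates for the linear Klein-Gordon equation}

The dispersive bound $\|e^{it\omega(D)}P_N\|_{L^1\to L^\infty}\lesssim N^{5/2}|t|^{-3/2}$ gives the classical Strichartz estimates~\cite{GV,KT}
\begin{equation}\label{str}
\|e^{it\omega(D)}P_Nf\|_{L^qL^r}\lesssim N^{\frac5{3q}}\|f\|_2,\qquad\frac2q+\frac3r=\frac32,\quad q>2.
\end{equation}
Let $\tau(t)$ be any piecewise constant choice among the triples of Lemma~\ref{boxes}. Then
\begin{equation}\label{L4}
\|P_{\tau_j(t)}e^{it\omega_j(D)}f\|_{L^4_{t,x}}\lesssim L^CN^{1/4}\theta^{1/2}\|f\|_2 .
\end{equation}
Indeed, the restriction of $\omega_j''$ to $e_\tau^\perp$ is definite, with eigenvalues at least $L^{-C}|a_j|$ in modulus. The derivatives of order $\ge2$ of $\omega_j$ are $O(|a_j|)$. Stationary phase in the two transverse variables gives
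$$
\|P_{\tau_j}e^{it\omega_j(D)}\|_{L^1\to L^\infty}\lesssim L^CN\theta^2|t|^{-1}.
$$
The projections have kernels bounded in $L^1$. So this bound is uniform in the size $\epsilon$, and it persists after composition with a second projection. The usual $TT^*$ argument gives~\eqref{L4}.

Finally, suppose that $\widehat f$ and $\widehat g$ vanish outside sets $A$ and $B$. In any dimension, Plancherel's theorem and Cauchy-Schwarz give
\begin{equation}\label{bil}
\|e^{it\omega(D)}f\;e^{it\omega'(D)}g\|^2_{L^2_{t,x}}\le\|f\|_2^2\|g\|_2^2\,\sup_{\xi,s}\int_{A\cap(\xi-B)}\delta_0\big(\omega(\eta)+\omega'(\xi-\eta)-s\big)\,d\eta.
\end{equation}

\subsection{Oscillatory integral operators}

\begin{lem}[H\"ormander~\cite{H}]\label{horm}
Let $a$ be supported in a ball of radius $K$ of $\R^m\times\R^m$, and let $\Psi$ be real. Assume that $a$, $\Psi$ and all their derivatives are bounded by $K$ on the $1/K$ neighbourhood of $\supp a$. Assume also that $|\det\partial_x\partial_y\Psi|\ge1/K$ on $\supp a$. Then, for $T\ge1$, the operator with kernel $a\,e^{iT\Psi}$ has norm $O(K^CT^{-m/2})$ on $L^2(\R^m)$.
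\end{lem}

The polynomial dependence on $K$ comes from the usual proof. Cut $a$ into pieces of diameter $K^{-C}$. On each piece, $|\nabla_x\Psi(x,y)-\nabla_x\Psi(x,y')|\ge K^{-C}|y-y'|$. Composing the operator with its adjoint and integrating by parts gives a kernel bounded by $K^C\langle T(y-y')\rangle^{-m-1}$.

\subsection{Atomic decomposition}\label{secatoms}

In the \emph{ordinary} case, let $\mu_f=|\widehat f|^2d\xi$ and $\nu=2$. In the \emph{angular} case, let $\mu_f$ be the image of this measure under $\xi\mapsto\xi/|\xi|$, and let $\nu=1$. Write $\ell(Q)$ for the side of a cube $Q\subset\R^3$. We call $f$ an \emph{atom of scale $\Theta$} if:
\begin{itemize}
\item $\|f\|_2\le1$;
\item $\mu_f$ is carried by a union of cubes with $\sum\ell(Q)^\nu\lesssim\Theta^\nu$;
\item $\mu_f(Q)\lesssim(\ell(Q)/\Theta)^\nu$ for every cube $Q$.
\end{itemize}

\begin{lem}\label{atoms}
Let $\widehat f$ be bounded and compactly supported. Then $f=\sum_\Theta c_\Theta f_\Theta$, where $\sum c_\Theta^2\lesssim\|f\|_2^2$ and each $f_\Theta$ is a countable convex combination of atoms of scale $\Theta$.
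\end{lem}

By density, such functions suffice in Propositions~\ref{tri} and~\ref{quad}.

\begin{proof}
For large $i$, we have $\mu_f(Q)\le2^{i+1}\ell(Q)^\nu$ for all dyadic cubes. We let $i$ decrease, and assume that the measure remaining at stage $i$ satisfies this bound. Remove its part on the maximal dyadic cubes whose remaining mass exceeds $2^i\ell(Q)^\nu$. What is left satisfies the bound for stage $i-1$. As $i\to-\infty$, nothing is left.

Let $c_i^2$ be the mass removed at stage $i$, and let $\Theta_i^\nu=2^{-i}c_i^2$. The selected cubes satisfy $\sum\ell(Q)^\nu\le\Theta_i^\nu$. The removed part has mass at most $2c_i^2(\ell(Q)/\Theta_i)^\nu$ in any dyadic cube. So the corresponding piece of $f$ is $c_i$ times an atom.

Group the indices with $\Theta\le\Theta_i<2\Theta$. In one group, $c_i\sim2^{i/2}\Theta^{\nu/2}$, so that $c_\Theta=\sum c_i\lesssim\max c_i$. The lemma follows.
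\end{proof}

\appendix

\section{Precise study of the resonances}

\subsection{Proof of Lemma~\ref{equal}}

Suppose that (i) fails. We may assume $\omega_1,\omega_2>0$. Then $|\omega_3|=\omega_1+\omega_2$ and $|\omega_3|/c_3^2=\omega_1/c_1^2+\omega_2/c_2^2$. In particular $1/c_3\le\max(1/c_1,1/c_2)$. Multiplying the two equalities and using Cauchy-Schwarz gives
$$
|\omega_3|/c_3\ge\omega_1/c_1+\omega_2/c_2.
$$
But $|\omega_j|/c_j$ is the length of the vector $(\xi_j,m/c_j)\in\R^4$, and $1/c_3<1/c_1+1/c_2$. This contradicts the triangle inequality.

Suppose that (ii) fails, with $\xi_3=0$ and $v_1=v_2$. If $\xi_1=0$, then $\phi=\pm m\pm m\pm m\ne0$. Otherwise $a_1=-a_2$. Since $a_j^{-2}=m^2c_j^{-4}+|\xi_1|^2c_j^{-2}$, this forces $c_1=c_2$ and $\omega_1=-\omega_2$. Then $\phi=\pm m\neq0$.

\subsection{Proof of Lemma~\ref{geom}}

\subsubsection{Bounded frequencies}
If $v_1=v_2=v$, then for $j=1,2$ we have $\xi_j=\omega_jv/c_j^2$ and $\omega_j=\pm m_j(1-|v|^2/c_j^2)^{-1/2}$. So $\phi$ is an analytic, semialgebraic function of $|v|^2$. It does not vanish at $v=0$, by Definition~\ref{ND}(ii). It therefore has finitely many zeros, which give the spheres.

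On these spheres $\xi_1,\xi_2\ne0$, and $\xi_3\neq0$ by (ii). Also $v_3\ne v$, since otherwise $0=\sum\xi_j=v\sum\omega_j/c_j^2$, contrary to (i).

On $\mathcal T$ we have $\sigma\ne0$, and at most one frequency vanishes. On $\mathcal T\setminus\mathcal R$ the velocities are distinct. Cases (a) and (b) follow by compactness.

\subsubsection{High frequencies}
In case (c), let 3 be the wave of lowest frequency. Outside a large ball, the function
$$
|\phi|+\min\big(|\sigma|,\,|v_1-v_2|,\,|v_2-v_3|,\,|v_3-v_1|\big)
$$
is positive, continuous and semialgebraic. A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially~\cite[Proposition 2.6.2]{BCR}. Applied to the reciprocal, this gives the lower bound $\gamma N^{-C}$. This settles the case $N\le C_0M^3$, for any fixed $C_0$.

Now let $N\ge C_0M^3$ with $C_0$ large, and let $|\phi|\le\gamma/M$. Then $c_1=c_2$, and $\omega_1,\omega_2$ have opposite signs. Hence $|v_1-v_2|\lesssim M/N$, and
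$$
\phi+O(M^2/N)=\omega_3-v_1\cdot\xi_3=\frac{m_3^2}{\omega_3}+(v_3-v_1)\cdot\xi_3.
$$
The last expression gives $|v_3-v_1|\gtrsim M^{-2}$, and the same follows for $|v_3-v_2|$. The middle expression shows that $c_3\ne c_1$, since $|\omega_3|-c_3|\xi_3|\gtrsim1/M$. Therefore
$$
|\sigma|=\big|a_1a_2a_3\big(c_1^{-2}\phi+(c_3^{-2}-c_1^{-2})\omega_3\big)\big|\sim N^{-2}.
$$

Finally, for $j=1,2$ let $\Gamma_j=|\omega_j|/m_j=(1-|v_j|^2/c_1^2)^{-1/2}\sim N$. The quantity $|m_1\Gamma_1-m_2\Gamma_2|=|\phi-\omega_3|$ lies between $\gamma$ and $CM$. This implies $|\Gamma_1-\Gamma_2|\gtrsim1$, by the lower bound if $m_1=m_2$ and by the upper bound otherwise. Since $|\Gamma_1-\Gamma_2|\lesssim N^3|v_1-v_2|$, we obtain~\eqref{G2}.

\subsection{Proof of Lemma~\ref{boxes}}

Confine $\xi_1$, or $\xi_2$, to a box of size $L^C$ whose axis $e$ points to its center. On $\supp p$ we have $|\xi_1\times\xi_3|=|\xi_2\times\xi_3|\le L^CN\theta$. So the components orthogonal to $e$ of all frequencies, and of all velocities, are $O(L^C\theta)$. We claim that $\xi_3$ then lies in $L^C$ boxes of size $L^C$ and axis $e$.

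If $\theta$ is larger than a fixed negative power of $L$, this follows from $|\xi_3|\le L$. Otherwise, let $h(r)$ be the value of $\phi$ when the confined frequency is at the center of its box and $\xi_3=re$. On $\supp p$ we have $|h(\xi_3\cdot e)|\le L^C\theta^2$, and $|h'(\xi_3\cdot e)|\ge1/(2L)$ by~\eqref{G1}. Moreover $|h''|\lesssim1$ and $|\xi_3|\le L$. So $\xi_3\cdot e$ lies in $L^C$ intervals of length $L^C\theta^2$, as claimed.

Let $\epsilon'=\epsilon L^{-C}$. Take a smooth partition of unity in $\xi_1$, into shells of thickness $\epsilon'\theta^2$ and sectors of angle $\epsilon'\theta/N$. For each piece, take a partition of unity in $\xi_3$ into boxes of size $\epsilon'$ along the axis of the sector. Let the $\pi_\tau$ be the products whose support meets $\supp p$, and center $\tau$ at a point of this intersection.

The claim for $\xi_1$ bounds the overlap of the $\tau_1$. The claim for $\xi_2$ bounds the overlap of the $\tau_2$, because it confines $\xi_1=-\xi_2-\xi_3$ to $(L/\epsilon)^C$ of the pieces.

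\end{document}
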